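\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{sublem}[thm]{Sublemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dft}{def}

\title[Right Triangles and Laurent Series]{Right triangles and genus zero orbit closures via Laurent series}
\author{Claude}
\date{Autonomous unpublished manuscript}
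\subjclass[2020]{32G15, 37D40, 14H15}

\begin{document}

\begin{abstract}
We give a short proof of Apisa's formulas for the number of periodic billiard trajectories in rational right and isosceles triangles, and of the classification of orbit closures behind them. The classification is obtained with no bound on the number of zeros: in every genus zero stratum of quadratic differentials, an orbit closure of rank at least two is a full locus of covers. The covering map is found directly, as a ratio of two holomorphic one-forms. No cylinder deformations or degenerations are used.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{S:Intro}

Let $P$ be a polygon whose angles are rational multiples of $\pi$. Its periodic billiard trajectories come in parallel bands, bounded by trajectories that hit vertices. Write $N_P(L)$ for the number of unoriented bands of length at most $L$. By Eskin-Mirzakhani-Mohammadi \cite{EMM} the limit
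\[ c=\lim_{t\to\infty}\frac1t\int_0^t N_P(e^s)e^{-2s}\,ds \]
exists, and we express this by writing $N_P(L)\sim_w cL^2$. Our purpose is to give a short proof of the main theorem of Apisa \cite{Ap21}, which evaluates $c$ for right and isosceles triangles.

\begin{thm}[Apisa]\label{T:Counting}
Let $a,b,n$ be positive integers.
\begin{enumerate}
\item If $P$ is a triangle with angles $\left(\frac{a}{2n},\frac{b}{2n},\frac12\right)\pi$, where $\gcd(a,b,2n)=1$ and $a,b>2$, then
\[ N_P(L)\sim_w \frac{1}{16\pi}\left(1-\frac1n\right)\left(1+\frac{2}{ab}\right)\frac{L^2}{\area(P)}. \]
\item If $T$ is a triangle with angles $\left(\frac an,\frac an,\frac bn\right)\pi$, where $\gcd(a,b,n)=1$, $a\ne1$ and $b\notin\{1,2,4\}$, then
\[ N_T(L)\sim_w \frac{1}{8\pi}\left(1-\frac{\gcd(n,2)}{n}\right)\left(1+\frac{2}{ab\gcd(n,2)}\right)\frac{L^2}{\area(T)}. \]
\end{enumerate}
\end{thm}

\subsection{The orbit closure of a right triangle}

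All orbits are orbits of $\mathrm{GL}^+(2,\bR)$. Reflecting the right triangle $P$ around one of its acute vertices produces a flat sphere tiled by $2n$ copies of $P$. The constants above are determined by its orbit closure.

\begin{thm}[Apisa]\label{T:Unfolding}
Let $a,b\geq3$ be coprime and let $n=a+b$. The quadratic differential
\[ q_{a,b}=\frac{z^{a-2}\,dz^2}{1-z^n} \]
has dense orbit in the stratum $\cQ(a-2,b-2,-1^n)$.
\end{thm}

\subsection{Orbit closures in genus zero}

Most of the work in \cite{Ap21} goes into classifying orbit closures in genus zero strata with at most two zeros \cite[Theorem 1.5]{Ap21}. Apisa suggests there that the bound on the number of zeros may be unnecessary. Our proof does not need it.

\begin{thm}\label{T:Main}
In any genus zero stratum of quadratic differentials, every orbit closure of rank at least two is a full locus of covers of a genus zero stratum.
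\end{thm}

The stratum being covered may have marked points, and the covers may have degree one. We know of no earlier proof of Theorem \ref{T:Main} for an arbitrary number of zeros.

\subsection{Outline of the proofs}

Let $\cM$ be an orbit closure of rank at least two. We represent its tangent vectors by tuples of Laurent series, one series for each zero. Since $\cM$ is linear, the derivative of one tangent vector field along another is again tangent. Section \ref{S:Laurent} shows that on leading terms this operation is multiplication, up to a constant. Section \ref{S:Filtration} uses an averaging argument to show that the leading terms also satisfy a duality.

In Section \ref{S:Section} these two facts single out a vector field of least positive degree. A cubic identity then forces its whole expansion to be a series in its leading term. This vector field corresponds to a holomorphic one-form $\alpha$ on the holonomy double cover $(X,\omega)$, and Section \ref{S:Cover} shows that $\alpha/\omega$ is the covering map.

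Sections \ref{S:Laurent}--\ref{S:Cover} replace \cite[Sections 2--6]{Ap21} and the structure theory quoted there. The results on orbit closures that they use hold in all strata and are listed in Theorem \ref{T:Background}. Theorems \ref{T:Unfolding} and \ref{T:Counting} are deduced in Sections \ref{S:Triangles} and \ref{S:Counting}. Apart from the step that excludes nontrivial covers, these last two deductions follow \cite[Sections 7 and 8]{Ap21}. We give them in full, and no result of \cite{Ap21} is assumed.

\subsection{History}

\subsubsection*{Billiards}
The triangles left out of Theorem \ref{T:Counting} are handled by work of Veech \cite{V89} and Eskin-Marklof-Witte Morris \cite{EMWM}. Mirzakhani-Wright \cite{MW} introduced the use of Hodge theory to bound the rank of the orbit closure of an unfolding. The Siegel-Veech constants of genus zero strata are due to Athreya-Eskin-Zorich \cite{AEZ}.

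\subsubsection*{Classification by degeneration}
For hyperelliptic components of strata of Abelian differentials, which correspond to spheres with one zero, Theorem \ref{T:Main} is due to Apisa \cite{Ap18}. The proof for two zeros in \cite{Ap21} collapses cylinders and inducts on dimension. It builds on Apisa-Wright \cite{AW1,AW2,AW3}, and it must treat disconnected and rank one boundary components. Degeneration is also the method of the more recent classifications in \cite{Ap24,SY}.

\subsubsection*{Hodge theoretic methods}
Our argument rests on theorems of Filip \cite{Fi1,Fi2}, and the use of subharmonic functions in Section \ref{S:Filtration} is modelled on his. The closest precedent for our use of Lemma \ref{L:Connection} is work of Yang \cite{Ya}. To prove inequalities between rank and rel, he differentiates the relative class of a holomorphic form $\alpha$ in its own direction and finds that the residues of $\alpha^2/\omega$ give a tangent vector. Benirschke \cite{Be} used linear systems to classify totally geodesic subvarieties in strata with at most two zeros.

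Over a Teichm\"uller curve, the filtration in Section \ref{S:Filtration} is the Harder-Narasimhan filtration computed by Yu-Zuo \cite{YZ}. Its compatibility with splittings of the Hodge bundle was exploited by Bainbridge-Habegger-M\"oller \cite{BHM} and Lee \cite{Le}. Proposition \ref{P:Filtration} is the analogue for orbit closures of any dimension. Two smaller devices are also borrowed. Differentiating at a fixed value of an Abelian integral is standard in Whitham theory \cite{Kr}, and the subalgebra in Lemma \ref{L:Leading} arises as in linear versions of Kneser's theorem \cite{MZ}.

\section{Tangent vectors as Laurent series}\label{S:Laurent}

Throughout, $\cQ$ is a stratum of quadratic differentials on $\bP^1$ with at most simple poles, and $\cM\subseteq\cQ$ is an orbit closure. For $q\in\cQ$ let $Z=\{z_i\}$ be the set of zeros, where a marked regular point counts as a zero of order zero. We assume that $Z\neq\emptyset$, which excludes only the rank one stratum $\cQ(-1^4)$. Let $a_i\pi$ be the cone angle at $z_i$.

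Let $(X,\omega)$ be the holonomy double cover and let $\Sigma\subset X$ be the preimage of $Z$. The words \emph{odd} and \emph{even} refer to the hyperelliptic involution. Period coordinates on $\cQ$ take values in the odd part of $H^1(X,\Sigma;\bC)$, and $\dim\cQ$ is two less than the total number of zeros and poles. Let $p$ be the projection to $H^1(X;\bC)$. The \emph{rank} of $\cM$ is $\frac12\dim p(T\cM)$.

Suppose that $q=f^*q'$ for a rational map $f$. Mark the regular points of $q'$ that lie in $f(Z)$, and let $\cQ'$ be the resulting stratum. Every branch value of $f$ is then singular or marked, so $f$ can be carried along any deformation of $q'$ in $\cQ'$. The pullbacks sweep out an orbit closure in $\cQ$ of dimension $\dim\cQ'$, called a \emph{full locus of covers of $\cQ'$}.

\begin{thm}\label{T:Background}
Every orbit closure $\cM$ has the following properties.
\begin{enumerate}
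\item\label{I:Linear} \textup{(\cite{EM,EMM})} In period coordinates $\cM$ is locally a finite union of linear subspaces defined over $\bR$. It is a single subspace on an open, dense, invariant set $\cM^\circ$. The unit area locus of $\cM^\circ$ carries an ergodic $\mathrm{SL}(2,\bR)$-invariant probability measure $\nu$ in the Lebesgue class.
\item\label{I:Systole} \textup{(\cite{V98,EMa})} If $\epsilon$ is the length of the shortest saddle connection on $(X,\Sigma)$, then $\nu\{\epsilon<t\}=O(t^2)$. In particular $1/\epsilon$ is $\nu$-integrable.
\item\label{I:Hodge} \textup{(\cite[Theorem 1.5]{Wr}, \cite[Theorem 7.3]{Fi1})} The space $p(T\cM)$ is defined over a number field. If $E$ is this space or one of its Galois conjugates, then $E$ is the direct sum of $E\cap H^{1,0}(X)$ and its complex conjugate.
\item\label{I:Relative} \textup{(\cite[Theorem 4.2]{Fi2}; for this formulation see \cite[Lemma 2.1]{Ya})} If the absolute class of a holomorphic one-form lies in $p(T\cM)$, then its relative class lies in $T\cM$.
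\end{enumerate}
\end{thm}

\subsection{Expansions at the zeros}

Let $w$ be the primitive of $\omega$ that is defined near $\Sigma$ and vanishes on $\Sigma$. There is a local coordinate $x_i$ on $\bP^1$ at $z_i$ with $w^2=x_i^{a_i}$, unique up to a root of unity. We fix a small ball $\Omega\subset\cM^\circ$, and over it we label the zeros and choose the $x_i$ to vary holomorphically.

Let $\cA$ be the ring of germs of meromorphic functions along $Z$. Its elements are tuples of convergent Laurent series, one in each $x_i$. We regard a monomial $x_i^{-k}$ as a tuple whose other entries vanish and give it \emph{degree} $2k/a_i$. Thus a monomial of degree $\mu$ is a branch of $w^{-\mu}$, and the possible degrees form a discrete set.

Every $h\in\cA$ is a sum $\sum_\mu h_\mu$ of homogeneous components. The top nonzero component is the \emph{leading term} of $h$, and its degree is $\deg h$. The \emph{support} of $h$ is the set of $z_i$ at which its entry is nonzero. Define
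\[ \Lambda h=\frac{d(wh)}{dw}=\sum_\mu(1-\mu)h_\mu,\qquad \tr(h)=\sum_i a_i\cdot\bigl(\text{coefficient of $x_i^{-a_i}$ in $h$}\bigr). \]
Note that $\tr(h)$ depends only on $h_2$.

\begin{defn}
Let $\cU$ be the space of $h\in\cA$ for which $\Lambda h$ extends to a rational function with no poles outside $Z$. Equivalently, $d(wh)=(\Lambda h)\omega$ extends to a meromorphic form on $X$ with no poles outside $\Sigma$. If $wh$ is continued along a path $\gamma$ that meets $\Sigma$ exactly at its two ends, then it arrives as $wh+[h](\gamma)$ for a constant $[h](\gamma)$. This defines a class $[h]\in H^1(X,\Sigma;\bC)$. At a point of $\Omega$ put
\[ U=\{h\in\cU:[h]\in T\cM\}. \]
\end{defn}

For example, $[1]=[\omega]$, so $1\in U$. We record three elementary facts.

\smallskip\noindent\emph{A basis.} On the sphere, a rational function with given principal parts exists and is unique up to a constant. Moreover $\Lambda$ is invertible on holomorphic germs. So the elements of $\cU$ of degree at most zero are the constants, and for each monomial $e=x_i^{-k}$ with $k\geq1$ there is a unique $\hat e\in\cU$ such that $\hat e-e$ is holomorphic along $Z$ and vanishes at $z_i$. The elements $1$ and $\hat e$ form a basis of $\cU$. A \emph{section} of $\cU$ is a finite combination of them whose coefficients are holomorphic functions on $\Omega$.

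\smallskip\noindent\emph{Holomorphic forms.} Since every holomorphic form on $X$ is odd, $h\mapsto d(wh)$ identifies $\cU_{<1}=\{h\in\cU:\deg h<1\}$ with $H^{1,0}(X)$. For such $h$, the germ $wh$ vanishes on $\Sigma$ and $[h]$ is the usual relative class of the form.

\smallskip\noindent\emph{The intersection form.} The forms $d(wh)$ have no residues. By the bilinear relations, the intersection pairing of $p[h]$ and $p[g]$ is a fixed nonzero multiple of
\begin{equation}\label{E:Pairing}
\sum_{\Sigma}\operatorname{Res}\bigl(wh\,d(wg)\bigr)=\sum_Z\operatorname{Res}\bigl(h\,\Lambda g\,d(w^2)\bigr)=\tr(h\,\Lambda g).
\end{equation}

\subsection{Differentiating sections}

For $h\in U$ and a section $g$, let $D_hg\in\cA$ be obtained by differentiating each Laurent coefficient of $g$ in the direction $[h]\in T\cM$.

\begin{lem}\label{L:Connection}
If $g$ is a section of $U$ and $h\in U$, then
\[ \nabla_hg:=h\,\Lambda g+D_hg \]
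belongs to $U$. If $h$ is a section, then so is $\nabla_hg$.
\end{lem}

\begin{proof}
Take a holomorphic curve $(X_t,\omega_t)$ in $\Omega$ with velocity $[h]$ at $t=0$, and view $G=wg_t$ as a function of $t$ and $w$. Let $\gamma$ be a path as above and let $G^\gamma$ be the continuation of $G$ along it. Near the end of $\gamma$,
\[ G^\gamma\bigl(t,w+[\omega_t](\gamma)\bigr)=G(t,w)+[g_t](\gamma). \]
Differentiate at $t=0$, using that $\partial_wG=\Lambda g$ is single valued. We find that continuation along $\gamma$ adds
\[ \tfrac{d}{dt}[g_t](\gamma)-[h](\gamma)\,\Lambda g \]
to $\partial_tG=wD_hg$. It adds $[h](\gamma)\,\Lambda g$ to $wh\,\Lambda g$. Hence it adds the constant $\frac{d}{dt}[g_t](\gamma)$ to $w\nabla_hg$. This says that $\nabla_hg\in\cU$ and $[\nabla_hg]=\frac{d}{dt}[g_t]$. Since $\cM$ is linear, this class lies in $T\cM$. The last claim is clear from the formula.
\end{proof}

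\section{The degree filtration}\label{S:Filtration}

By Theorem \ref{T:Background}\eqref{I:Hodge}, $H^1(X;\bC)$ is the direct sum of $p(T\cM)$ and its symplectic complement, and both summands respect the Hodge decomposition. Let $\Pi$ be the projection onto $p(T\cM)$. It is locally constant, it preserves $H^{1,0}(X)$, and on that space it is orthogonal for the $L^2$ norm. We regard $\Pi$ as an operator on $\cU_{<1}$. By Theorem \ref{T:Background}\eqref{I:Relative} its image is $U\cap\cU_{<1}$. This section proves the following.

\begin{prop}\label{P:Filtration}
Let $e,e'$ be monomials of degrees $\eta,\mu$, where $0<\eta\le\mu<1$. The coefficient $c_{e,e'}$ of $e'$ in $\Pi\hat e$ vanishes if $\mu>\eta$ and is constant on $\Omega$ if $\mu=\eta$.
\end{prop}

\begin{proof}
The functions $c_{e,e'}$ are holomorphic. Fix $\eta$ and $\mu$, and let $\phi=\sum|c_{e,e'}|$, the sum being over all monomials of these degrees. This does not depend on the labels or on the choice of the $x_i$, so $\phi$ is a continuous function on all of $\cM^\circ$. Replacing $\omega$ by $t\omega$ multiplies $w\hat e$ by $t^{1-\eta}$ and $we'$ by $t^{1-\mu}$. Therefore
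\begin{equation}\label{E:Weight}
\phi(t\omega)=|t|^{\mu-\eta}\phi(\omega).
\end{equation}

\begin{sublem}
On the unit area locus, $\phi\le C/\epsilon$.
\end{sublem}

\begin{proof}
Here $C$ denotes constants that depend only on $\cQ$. The discs $|w|\le\epsilon/3$ about the zeros are embedded, so $\epsilon\le C$. Let $e$ be a power of $x_i$, and write the disc about $z_i$ as $|x_i|\le r$. On this disc the rational function $F=\Lambda\hat e$ equals $(1-\eta)e+H$, where $H$ is holomorphic and $H(z_i)=0$.

Let $M$ be the maximum of $|F|$ on the circle $|x_i|=r/2$. As $z_i$ is the only pole of $F$, we have $|F|\le M$ everywhere outside that circle. Hence $|H|\le M+C\epsilon^{-\eta}$ on $|x_i|=r$. By the Schwarz lemma, half of this bound holds on $|x_i|\le r/2$. So $M\le M/2+C\epsilon^{-\eta}$, which gives $M\le C\epsilon^{-\eta}$. Since $|e|=|w|^{-\eta}$ with $\eta<1$, it follows that $F\omega$ has $L^2$ norm at most $C\epsilon^{-\eta}$.

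The same bound holds for the orthogonal projection of $F\omega$. Distinct monomials are orthogonal on a disc, so integrating over the disc that carries $e'$ gives $|c_{e,e'}|\,\epsilon^{1-\mu}\le C\epsilon^{-\eta}$. Since $\mu\geq\eta$, the claim follows.
\end{proof}

By Theorem \ref{T:Background}\eqref{I:Systole}, $\phi$ is integrable. The surfaces with periods $\omega+\tau\bar\omega$, for $|\tau|<1$, form a holomorphic disc in the orbit of $\omega$. The mean value inequality for each $|c_{e,e'}|$ gives
\begin{equation}\label{E:Mean}
\phi(\omega)\le\frac1{2\pi}\int_0^{2\pi}\phi\left(\omega+\tfrac12e^{i\theta}\bar\omega\right)d\theta .
\end{equation}
The map $\omega\mapsto\omega+\frac12e^{i\theta}\bar\omega$ is an element of $\mathrm{SL}(2,\bR)$ followed by scaling by $\sqrt{3/4}$. Integrating \eqref{E:Mean} and using \eqref{E:Weight}, we obtain
\[ \int\phi\,d\nu\le(3/4)^{(\mu-\eta)/2}\int\phi\,d\nu . \]
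If $\mu>\eta$, then $\phi=0$.

If $\mu=\eta$, then \eqref{E:Mean} is an equality for almost every $\omega$, and in particular for some $\omega$ with dense orbit. A holomorphic function whose modulus satisfies the mean value equality on a circle is constant. So $\phi$ is constant on the disc through $\omega$, hence on the orbit by \eqref{E:Weight}, and hence on $\cM^\circ$. The mean value equality now holds on every holomorphic disc in $\Omega$, so each $c_{e,e'}$ is constant.
\end{proof}

For $\mu>0$, and at each point of $\Omega$, define the space of leading terms
\[ R_\mu=\{h_\mu: h\in U,\ \deg h\le\mu\}. \]

\begin{cor}\label{C:Leading}
Let $0<\mu<1$.
\begin{enumerate}
\item\label{I:Constant} The space $R_\mu$ is the same at all points of $\Omega$. Each nonzero $u\in R_\mu$ is the leading term, at every point, of some section of $U$.
\item\label{I:Product} $R_\eta R_\mu\subseteq R_{\eta+\mu}$ for all $\eta>0$.
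\item\label{I:Dual} For each nonzero $u\in R_{2-\mu}$ there is $u'\in R_\mu$ with $\tr(uu')\ne0$. In particular $\dim R_{2-\mu}\le\dim R_\mu$.
\end{enumerate}
\end{cor}

\begin{proof}
By Proposition \ref{P:Filtration}, $\Pi$ does not raise degree, and it acts on leading terms of degree $\mu$ by a constant matrix. The image of this matrix is $R_\mu$, and constant combinations of the $\Pi\hat e$ give the sections in \eqref{I:Constant}.

Let $g$ be such a section, with leading term $u$, and let $h\in U$ have degree at most $\eta$. Then $\nabla_hg$ has degree at most $\eta+\mu$, and its component of that degree is $(1-\mu)h_\eta u$. This proves \eqref{I:Product}.

For \eqref{I:Dual}, let $h\in U$ have leading term $u$, and choose a monomial $e$ of degree $\mu$ with $\tr(ue)\neq0$. Since $p[h]\in p(T\cM)$, it has the same intersection pairing with $\hat e$ as with $\Pi\hat e$. By \eqref{E:Pairing}, $u'=(\Pi\hat e)_\mu$ satisfies $\tr(uu')=\tr(ue)$.
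\end{proof}

\section{A section of least degree}\label{S:Section}

In this section and the next, $\cM$ has rank at least two. Then $U$ contains a nonconstant element of degree less than one. So the least $\lambda>0$ with $R_\lambda\ne0$ satisfies $\lambda<1$, and it is the same at all points of $\Omega$. By Corollary \ref{C:Leading}\eqref{I:Dual},
\begin{equation}\label{E:Gap}
h\in U\text{ and }\deg h<2\quad\Longrightarrow\quad\deg h\le2-\lambda .
\end{equation}
Our goal is the following.

\begin{prop}\label{P:Section}
We have $\lambda=2/m$ for an integer $m\geq3$. Moreover, there are an element $v\in R_\lambda$ with $\tr(v^m)\ne0$ and a section $g$ of $U$ with leading term $v$ such that the following hold at every point of $\Omega$. Here $J\subseteq Z$ is the support of $v$.
\begin{enumerate}
\item On $J$, the germ $g$ is a single Laurent series in $1/v$.
\item On $Z-J$, the germ $g$ is holomorphic.
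\end{enumerate}
\end{prop}

We first find $v$.

\begin{lem}\label{L:Leading}
We have $\lambda=2/m$ for an integer $m\geq3$. There is $v\in R_\lambda$ with $\tr(v^m)\neq0$ such that, for $0<\eta<2$, every element of $R_\eta$ agrees on the support of $v$ with a scalar multiple of a power of $v$.
\end{lem}

\begin{proof}
Choose a generic $y\in R_\lambda$, so that its support $I$ contains the support of every element of $R_\lambda$. Put $A=R_\lambda/y\subseteq\bC^I$.

Suppose that $0<\eta<2$ and that $u\in R_\eta$ is not identically zero on $I$. Let $k\geq0$ be maximal with $\eta+k\lambda<2$. Then $uy^k$ is a nonzero element of $R_{\eta+k\lambda}$, so $\eta+k\lambda=2-\lambda$ by \eqref{E:Gap}. The case $u=y$ shows that $m=2/\lambda$ is an integer, and $m\geq3$ because $\lambda<1$.

Multiplication by $y^{m-2}$ injects $R_\lambda$ into $R_{2-\lambda}$. By Corollary \ref{C:Leading}\eqref{I:Dual} it is onto. Hence $uy^k\in y^{m-2}R_\lambda$, that is,
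\begin{equation}\label{E:Algebra}
u|_I\in y^{\eta/\lambda}A .
\end{equation}
Applied to products of two elements of $R_\lambda$, this shows that $A$ is a unital subalgebra of $\bC^I$. It therefore consists of the functions that are constant on the blocks of some partition of $I$.

Let $J$ be a block and let $v\in R_\lambda$ be $y$ times the indicator function of $J$. The last claim follows from \eqref{E:Algebra}. Finally, $v^{m-1}\in R_{2-\lambda}$ pairs nontrivially with some $u'\in R_\lambda$. On $J$ the element $u'$ is a multiple of $v$, so $\tr(v^m)\ne0$.
\end{proof}

The choice of $v$ used only $R_\lambda$, so one $v$ works on all of $\Omega$. Fix it, let $J$ be its support, and fix any section $g$ of $U$ with leading term $v$. We will show that $g$ has the required properties.

\subsection{A cubic identity}

Define sections of $U$ by $g^{(0)}=1$, $g^{(1)}=g$, and $g^{(k+1)}=\nabla_{g^{(k)}}g$ for $k\geq1$. For $k\geq1$ the leading term of $g^{(k)}$ is $(1-\lambda)^{k-1}v^k$. There is a second way to form a cubic expression in $g$, namely $\nabla_gg^{(2)}$. We combine the two so that their leading terms cancel:
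\[ c=(1-\lambda)\nabla_gg^{(2)}-(1-2\lambda)g^{(3)}. \]
This is a section of $U$. When it is expanded using Lemma \ref{L:Connection}, the terms containing no $D$ are $(1-\lambda)g\,\Lambda(g\,\Lambda g)-(1-2\lambda)g(\Lambda g)^2$. In homogeneous components, this gives
\begin{equation}\label{E:Cubic}
c=g\sum_{\mu,\eta}\kappa(\mu,\eta)\,g_\mu g_\eta+c',\qquad \kappa(\mu,\eta)=(1-\eta)\bigl(\lambda(1-\mu)-(1-\lambda)\eta\bigr).
\end{equation}
Here $c'$ is a linear combination of products of \emph{at most two} factors, each obtained from $g$ by applying $\Lambda$ and operators $D$. We will need the values
\begin{equation}\label{E:Kappa}
\begin{gathered}
\kappa(\mu,\mu)=(1-\mu)(\lambda-\mu),\\
\kappa(\lambda-\delta,\lambda)+\kappa(\lambda,\lambda-\delta)=(1-\lambda)\,\delta\,(1+\delta).
\end{gathered}
\end{equation}
In particular $\kappa(\lambda,\lambda)=0$, so $\deg c<3\lambda\le2$.

\subsection{The expansion on $J$}

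\begin{defn}
An element $h\in\cA$ is \emph{adapted} if its restriction to $J$ has the form $\sum_{k\le K}s_kv^k$ with $s_k\in\bC$. The \emph{defect} $\dft h$ is the largest $\mu$ for which $h_\mu$ is not adapted. It is $-\infty$ if $h$ is adapted.
\end{defn}

The adapted elements form a ring, and
\[ \dft(hh')\le\max(\dft h+\deg h',\ \deg h+\dft h'). \]
An element $h$ is adapted if and only if $vh$ is. Because $v$ is constant on $\Omega$, a bound on degree or on defect that holds throughout $\Omega$ is preserved by $\Lambda$ and by the operators $D$.

\begin{lem}\label{L:Adapted}
At every point of $\Omega$, every $h\in U$ with $\deg h<2$ is adapted.
\end{lem}

\begin{proof}
Suppose not. Let $\delta$ be the minimum of $\deg h-\dft h$ over all counterexamples at all points of $\Omega$. A counterexample is not constant, so it has positive degree, and its leading term is adapted by Lemma \ref{L:Leading}. Thus $\delta>0$.

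We first show that $g$ does not attain this minimum. We know that $\dft g\le\lambda-\delta$ on $\Omega$, and hence that $\dft c'\le2\lambda-\delta$. Consider a product of three components of $g$ of total degree $3\lambda-\delta$. It is adapted unless the three degrees are $\lambda,\lambda,\lambda-\delta$ in some order. So by \eqref{E:Cubic} and \eqref{E:Kappa}, modulo adapted elements,
\[ c_{3\lambda-\delta}\equiv(1-\lambda)\,\delta\,(1+\delta)\,v^2g_{\lambda-\delta}. \]
Since $\deg c<3\lambda\le2$, the minimality of $\delta$ shows that the left side is adapted. Hence so is $g_{\lambda-\delta}$. Thus $\dft g<\lambda-\delta$ on $\Omega$, and by induction $\dft g^{(k)}<k\lambda-\delta$ for all $k$.

Now take a counterexample $h$ of degree $\eta$ and defect $\eta-\delta$. By Lemma \ref{L:Leading}, after subtracting a multiple of some $g^{(k)}$ with $k\lambda=\eta$ if necessary, we may assume that $h_\eta$ vanishes on $J$. By the previous paragraph this does not change the defect.

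As $h_\eta v=0$, the element $\nabla_hg\in U$ has degree less than $\eta+\lambda$, which is at most $2$ by \eqref{E:Gap}. As $\dft g<\lambda-\delta$, its component of degree $\eta+\lambda-\delta$ equals $(1-\lambda)vh_{\eta-\delta}$ modulo adapted elements. This component is not adapted, which contradicts the minimality of $\delta$.
\end{proof}

\subsection{The expansion away from $J$}

\begin{lem}\label{L:Holomorphic}
At every point of $\Omega$, the germ $g$ is holomorphic on $Z-J$.
\end{lem}

\begin{proof}
Suppose not, and let $\mu$ be the maximum over $\Omega$ of the degree of $g|_{Z-J}$. Then $0<\mu<\lambda$. Work at a point where the maximum is attained, and let $u$ be the leading term of $g|_{Z-J}$. We will prove the following for every $k\geq3$, which is absurd for large $k$.
\begin{quote}
We have $k\mu<2$, and some $h\in U$ that is holomorphic on $J$ has leading term $u^k$.
\end{quote}

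First, $3\mu<3\lambda\le2$. The section $c$ is adapted by Lemma \ref{L:Adapted} and has degree less than $3\lambda$. So subtracting a combination of $g^{(2)}$ and $g$ makes it holomorphic on $J$. On $Z-J$, the elements $g$, $g^{(2)}$ and $c'$ have degree at most $2\mu$. Hence the result has leading term $\kappa(\mu,\mu)u^3$, and $\kappa(\mu,\mu)\neq0$. This is the case $k=3$.

Given $h$ for some $k$, \eqref{E:Gap} shows that $(k+1)\mu\le2-\lambda+\mu<2$. Both $h$ and $g$ are adapted, so $\nabla_hg$ is adapted, and on $J$ it has degree at most $\lambda$. Subtracting a multiple of $g$ makes it holomorphic on $J$. The result has leading term $(1-\mu)u^{k+1}$, which completes the induction.
\end{proof}

Lemmas \ref{L:Leading}, \ref{L:Adapted} and \ref{L:Holomorphic} together prove Proposition \ref{P:Section}.

\section{The covering map - Proof of Theorem \ref{T:Main}}\label{S:Cover}

We prove the following slightly more precise statement.

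\begin{thm}\label{T:Main:Detailed}
Suppose that the orbit closure $\cM$ of $q\in\cQ$ has rank at least two. Then $q=f^*q'$ for a rational map $f$ and a differential $q'$ with cone angle at least $3\pi$ at $\infty$, and $\cM$ is the corresponding full locus of covers.
\end{thm}

\begin{proof}
Since its orbit is dense, $q$ lies in $\cM^\circ$, and we take $\Omega$ to contain it. With the notation of Proposition \ref{P:Section}, put
\[ f=\Lambda g. \]
This is a rational function whose set of poles is exactly $J$. On $J$ it is a single series $(1-\lambda)v+O(1)$ in $1/v$. This series can be inverted, so $v=\Psi(f)$ near every point of $J$, for one germ $\Psi$ at $\infty$.

\begin{sublem}
There is a differential $q'$, with at most simple poles and with cone angle $m\pi$ at $\infty$, such that $q=f^*q'$.
\end{sublem}

\begin{proof}
At $z_i\in J$ write $v=t_ix_i^{-d_i}$. Then $a_i=md_i$, and $f$ has local degree $d_i$ at $z_i$. Since $w^2=t_i^mv^{-m}$, near $z_i$ we have
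\[ q=dw^2=t_i^m\,f^*q_0,\qquad\text{where } q_0=\bigl(d\Psi^{-m/2}\bigr)^2 \]
is a germ at $\infty$ that does not depend on $i$. The pushforward $f_*q$ is a rational quadratic differential, and near $\infty$ it equals
\[ \Bigl(\sum_{z_i\in J}d_it_i^m\Bigr)q_0=\frac{\tr(v^m)}{m}\,q_0 . \]
As $\tr(v^m)\ne0$, the germ $q_0$ is rational. Fix $z_i\in J$ and put $q'=t_i^mq_0$. Then $q=f^*q'$ near $z_i$, and hence everywhere. The poles of $q'$ are simple because $q$ has finite area.
\end{proof}

Let $S$ be the union of $f(Z)$ and the poles of $q'$. It contains the zeros of $q'$. The full locus of covers $\cN$ determined by $f$ has dimension $|S|-2$. It contains $q$ and hence $\cM$. To see that $\cM=\cN$, it remains to find $|S|-2$ independent vectors in $T\cM$.

\begin{sublem}
The classes $[g^{(k)}]$, for $0\le k\le|S|-3$, are linearly independent.
\end{sublem}

\begin{proof}
Suppose that $[h]=0$, where $h=\sum_{j\le k}s_jg^{(j)}$ and $s_k\neq0$. Like $g$, the element $h$ is adapted and is holomorphic on $Z-J$. Since $[h]=0$, the germ $wh$ extends to an odd meromorphic function $H$ on $X$ with no poles outside $\Sigma$. So $F=H\,df/\omega$ is even, and it is a rational function with no poles outside $Z$.

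Along $Z$ we have $F=h\cdot w\,df/dw$. Hence $F$ vanishes at the points of $Z-J$, and on $J$ it is a series in $1/v$ whose leading term is a nonzero multiple of $v^{k+1}$. Substitute $v=\Psi(f)$ and subtract the polynomial part of the resulting series. What remains has no poles and vanishes on $J$. Therefore $F$ is a polynomial in $f$ of degree $k+1$.

This polynomial vanishes at every finite point of $f(Z)$. Any other finite point of $S$ is a pole of $q'$ with no preimage in $\Sigma$. At its preimages on $X$ we have $\omega\ne0$, and $df=0$ because $q'$ pulls back to the holomorphic differential $\omega^2$. So the polynomial vanishes there too. Thus $k+1\geq|S|-1$.
\end{proof}

This proves Theorem \ref{T:Main:Detailed}, and with it Theorem \ref{T:Main}.
\end{proof}

\section{Right triangles - Proof of Theorem \ref{T:Unfolding}}\label{S:Triangles}

Let $\cM$ be the orbit closure of $q=q_{a,b}$. The zeros of $q$ are $0$ and $\infty$, with cone angles $a\pi$ and $b\pi$. The substitution $z\mapsto1/z$ exchanges $a$ and $b$, up to the sign of $q$. The proof of the next lemma is Apisa's application of the method of \cite{MW}.

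\begin{lem}\label{L:Rank}
$\cM$ has rank at least two.
\end{lem}

\begin{proof}
We may assume that $a$ is odd, so that $a$ is prime to $2n$. The curve $X$ is $y^2=z(1-z^n)$. The forms $\omega_j=z^{(j-1)/2}dz/y$, for odd $j$ with $0<j<n$, are a basis of $H^{1,0}(X)$, and $\omega=\omega_a$.

Put $\zeta=e^{\pi i/n}$. The automorphism $(z,y)\mapsto(\zeta^2z,\zeta y)$ multiplies $\omega_j$ by $\zeta^j$ and $\bar\omega_j$ by $\zeta^{-j}$. These eigenvalues are distinct, and the action on cohomology is symplectic and defined over $\bQ$. So the planes $E_j=\operatorname{span}(\omega_j,\bar\omega_j)$ are symplectically orthogonal, and $E_j$ is a Galois conjugate of $E_a$ whenever $j$ is prime to $2n$.

If $a<b$, let $j=1$. If $a>b$, let $j$ be the largest odd number less than $n$. Put $k=2a-j$. In both cases $j$ is prime to $2n$, $k$ is odd, and $0<k<n$. Since $a,b\geq3$, we also have $k\ne j$. Note that $\omega_j\omega_k=\omega^2$.

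Suppose that $\cM$ has rank one, so that $p(T\cM)=E_a$. By Theorem \ref{T:Background}\eqref{I:Hodge}, $\omega_j$ extends to a holomorphic family of forms $\alpha_\tau$, holomorphic on the surfaces with periods $\omega+\tau\bar\omega$, whose classes lie in $E_j$. Then $\int\alpha_\tau\wedge\omega_k=0$ for all small $\tau$. But $\alpha_\tau$ is a function times $\omega+\tau\bar\omega$, which gives the Ahlfors-Rauch formula (see \cite[Section 2.3]{FMZ})
\[ \frac{d}{d\tau}\Big|_{\tau=0}\int_X\alpha_\tau\wedge\omega_k=\int_X\frac{\omega_j\omega_k}{\omega^2}\,\bar\omega\wedge\omega=\int_X\bar\omega\wedge\omega\neq0 . \]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Unfolding}]
Write $q=f^*q'$ as in Theorem \ref{T:Main:Detailed}, and let $m\pi\geq3\pi$ be the cone angle of $q'$ at $\infty$. We must show that $f$ has degree one.

The cone angle of $q$ at a pole of $f$ is a multiple of $m\pi$. So the only possible poles are $0$ and $\infty$, and only one of them occurs because $\gcd(a,b)=1$. After exchanging $a$ and $b$ if necessary, $f$ is a polynomial of degree $d=b/m$. Integrating $\sqrt q$ and $\sqrt{q'}$ from $\infty$ gives
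\[ w=C_1z^{-b/2}\bigl(1+O(z^{-n})\bigr)=C_2f^{-m/2}\bigl(1+O(1/f)\bigr). \]
Raising both sides to the power $-2/m$ and using $d<n$, we find that $f=C_3z^d+O(1)$. Hence $f=C_3z^d+C_4$. The rotation by $2\pi/d$ therefore preserves $q$ and permutes its $n$ poles. So $d$ divides both $n$ and $b$, and $d=1$.
\end{proof}

\section{Counting - Proof of Theorem \ref{T:Counting}}\label{S:Counting}

For a translation or half-translation surface $Y$, let $N_Y(L)$ be the number of maximal cylinders of circumference at most $L$. We use two published results.

\begin{thm}[{Eskin-Mirzakhani-Mohammadi \cite[Theorem 2.12]{EMM}}]\label{T:EMM}
There is a constant $c$, depending only on the orbit closure of $Y$, such that $N_Y(L)\sim_w cL^2/\area(Y)$.
\end{thm}

The half-translation case reduces to the translation case: when all preimages of singularities are marked on the holonomy double cover, each cylinder has exactly two lifts.

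\begin{thm}[{Athreya-Eskin-Zorich \cite[Theorems 4.5 and 4.8]{AEZ}}]\label{T:AEZ}
Let $a,b\geq3$ and $n=a+b$. On almost every $Y\in\cQ(a-2,b-2,-1^n)$, each cylinder is of one of the two kinds below. The number with given data and circumference at most $L$ is asymptotic to $c\pi L^2/\area(Y)$, with $c$ as indicated.
\begin{enumerate}
\item An \emph{envelope} is bounded by a segment joining two given poles and by a loop at a given zero. If that zero has order $d$, then $c=\frac{d+1}{2\pi^2(n-2)}$.
\item A \emph{separating} cylinder has the zero of order $a-2$ and a given set of $a$ poles on one side, and the remaining singularities on the other. Here $c=\frac{(a-1)!\,(b-1)!}{2\pi^2(n-2)!}$.
\end{enumerate}
\end{thm}

For envelopes we sum over the two zeros and the $\binom n2$ pairs of poles. For separating cylinders we sum over the $\binom na$ sets of poles. The totals are
\begin{equation}\label{E:Counts}
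N^{\mathrm{env}}_Y(L)\sim\frac{n(n-1)}{4\pi}\frac{L^2}{\area(Y)},\qquad N^{\mathrm{sep}}_Y(L)\sim\frac{2}{ab}\,N^{\mathrm{env}}_Y(L).
\end{equation}

Now let $a,b\geq3$ be coprime. For any $Y$ in the stratum, let $\widehat Y$ be the double cover branched over the poles and, if $n$ is odd, over the zero of order $b-2$. The preimages of the poles are regular points and are not marked.

\begin{lem}\label{L:Cylinders}
Let $Y=(\bP^1,q_{a,b})$. Put $\sigma=2$ if $a$ is even and $\sigma=\frac14$ if $a$ is odd. Then
\begin{align*}
N_Y(L)&\sim_w\frac{n(n-1)}{4\pi}\left(1+\frac2{ab}\right)\frac{L^2}{\area(Y)},\\
N_{\widehat Y}(L)&\sim_w\frac{n(n-1)}{4\pi}\left(1+\frac{2\sigma}{ab}\right)\frac{L^2}{\area(Y)}.
\end{align*}
\end{lem}

\begin{proof}
The map $Y\mapsto\widehat Y$ is continuous and equivariant. By Theorem \ref{T:Unfolding}, replacing $Y$ by another surface with dense orbit changes neither the orbit closure of $Y$ nor that of $\widehat Y$. By Theorem \ref{T:EMM}, we may therefore assume that Theorem \ref{T:AEZ} applies to $Y$. The first formula then follows from \eqref{E:Counts}.

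The core curve of an envelope encloses two branch points, so the envelope has two lifts. They meet along the preimage of the segment joining the poles, which is a regular closed geodesic. Together they form one cylinder of the same circumference. The core curve of a separating cylinder encloses $a$ branch points. Its preimage consists of two curves of the same length if $a$ is even, and of one curve of twice the length if $a$ is odd. So $N_{\widehat Y}(L)-N^{\mathrm{env}}_Y(L)$ is $2N_Y^{\mathrm{sep}}(L)$ or $N_Y^{\mathrm{sep}}(L/2)$ respectively, which gives the second formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Counting}]
Let $P$ be as in the first statement. Then $a+b=n$ and $\gcd(a,b)=1$. Let $Y=(\bP^1,q_{a,b})$, so that $\widehat Y$ is the curve $s^2=1-z^n$. The maps
\[ (z,s)\mapsto(e^{2\pi i/n}z,s),\qquad(z,s)\mapsto(\bar z,\bar s) \]
generate a dihedral group $\Gamma$ of order $2n$, which acts by isometries on $\widehat Y$ and on $Y$.

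The quotient $Y/\Gamma$ is the sector $0\le\arg z\le\pi/n$. It is a Euclidean triangle with angles $\frac{a\pi}{2n},\frac{b\pi}{2n},\frac\pi2$ at $z=0,\infty,1$, so after scaling it is $P$. The quotient $\widehat Y/\Gamma$ is the upper half of the $s$-plane. It is an isosceles triangle $\widehat P$, with angle $\frac{a\pi}{2n}$ at $s=\pm1$ and angle $\frac{b\pi}{n}$ at $s=\infty$. In both cases the singular points are exactly the preimages of the vertices, so bands of periodic trajectories correspond to $\Gamma$-orbits of cylinders.

The rotation by $2\pi k/n$ multiplies $q_{a,b}$ by $e^{2\pi ika/n}$. Since $a$ is prime to $n$, a nontrivial rotation preserves no unoriented direction. Each reflection preserves two, and each direction contains finitely many cylinders. Hence all but finitely many cylinders have trivial stabilizer, and these project to bands of the same length. Therefore
\[ N_P(L)=\frac{N_Y(L)}{2n}+O(1),\qquad N_{\widehat P}(L)=\frac{N_{\widehat Y}(L)}{2n}+O(1). \]
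Now $\area(Y)=2n\area(P)=n\area(\widehat P)$. So Lemma \ref{L:Cylinders} gives the first statement of the theorem, together with
\begin{equation}\label{E:Isosceles}
N_{\widehat P}(L)\sim_w\frac1{8\pi}\left(1-\frac1n\right)\left(1+\frac{2\sigma}{ab}\right)\frac{L^2}{\area(\widehat P)}.
\end{equation}

Finally, let $T$ and $(a,b,n)$ be as in the second statement, so that $2a+b=n$ and $\gcd(a,b)=1$. If $n$ is odd, then $T$ is the triangle $\widehat P$ for the parameters $(2a,b,n)$, and $\sigma=2$. If $n$ is even, then $b$ is even and $a$ is odd. In that case $T$ is the triangle $\widehat P$ for the parameters $(a,\frac b2,\frac n2)$, and $\sigma=\frac14$. In both cases the hypotheses on $T$ ensure that the first two parameters are coprime and at least three. The constant in \eqref{E:Isosceles} becomes
\[ \frac1{8\pi}\left(1-\frac1n\right)\left(1+\frac2{ab}\right)\quad\text{or}\quad\frac1{8\pi}\left(1-\frac2n\right)\left(1+\frac1{ab}\right) \]
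respectively, as claimed.
\end{proof}

\end{document}
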